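\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{example}{Example}[section]
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}
\newcommand{\db}{\bar\partial}
\newcommand{\ML}{\textup{(M.2)}$^{\log}_N$}

\title{THE MAXIMAL CLASS OF INITIAL DATA FOR GLOBAL SMOOTH FLOWS OF THE KDV HIERARCHY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand\qedsymbol{$\blacksquare$}
\maketitle

\textbf{Abstract}

Kong, Kotani and Zhang gave sufficient conditions for the KdV equation of odd order $M$ to be solvable for all times. We determine exactly which smooth initial data have a global smooth solution, assuming nothing at infinity about the data or the solution. The criterion is stated both through the Weyl-Titchmarsh functions and as a local condition on the potential. In particular, every global smooth solution is $o(|x|^{2/(M-1)})$, and this growth condition is also sufficient for data that do not oscillate too fast.

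\textbf{Keywords}: KdV hierarchy; unbounded initial data; Weyl-Titchmarsh functions; $A$-amplitude; $\db$-equation; Riccati equation.

\section{Introduction}

We take the Korteweg-de Vries equation in the form
\begin{equation}\label{kdv}
\partial_tq=\tfrac14\partial_x^3q-\tfrac32q\partial_xq,\qquad q(x,0)=q_0(x).
\end{equation}
All potentials and solutions are real. To write the higher equations, let $\mu=\zeta+\sum_{j\ge1}\mu_j\zeta^{-j}$ be the formal solution of
\begin{equation}\label{ric}
\partial_xm=m^2-q-\zeta^2,
\end{equation}
and let $\mu^{(n)}$ be its partial sum over $j\le n$. Define differential polynomials $R_j$ in $q$ by $2\zeta/(\mu(\zeta)-\mu(-\zeta))=\sum_{j\ge0}R_j\zeta^{-2j}$. The equation of odd order $M$ is
\[
\mathrm{KdV}_M:\qquad \partial_tq=-2\partial_xR_{(M+1)/2},
\]
and $\mathrm{KdV}_3$ is \eqref{kdv}. Throughout, $M\ge3$ is odd and $\gamma=1/(M-1)$.

The study of unbounded solutions goes back to Menikoff \cite{Me}. Bondareva and Shubin \cite{BS} solved \eqref{kdv} for all times when $q_0^{(j)}=o(|x|^{1-j})$ for every $j$. In the other direction, the solution $2x/(3t+2)$ blows up, and Pokhozhaev \cite{Po} found conditions on $q_0$ that exclude global solutions. Kotani \cite{Ko} constructed the flows of the hierarchy from the Weyl-Titchmarsh functions (WT-functions) of $L_{q_0}=-\partial_x^2+q_0$, assuming this operator to be bounded from below. Zhang \cite{Zh} verified Kotani's hypotheses on $W^{2M-1,\infty}$. For \eqref{kdv}, Wang \cite{Wa} recently proved global well-posedness in $C_b^\infty$, and uniqueness of bounded solutions is due to Chapouto, Killip and Vi\c{s}an \cite{CKV}.

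The closest work is that of Kong, Kotani and Zhang \cite{KKZ}, who removed the semiboundedness from Kotani's construction. Their potentials are bounded from above, satisfy $q_0\ge-c(1+|x|)^\alpha$ with $\alpha<2\gamma$, and obey a condition on the derivatives. They suggest that $o(|x|)$ is the critical growth for \eqref{kdv}. Our aim is to replace their sufficient conditions by necessary and sufficient ones.

Put $z=-\zeta^2$ and $\Omega=\C\setminus(\R\cup i\R)$. Let $m_\pm$ be the WT-functions of $L_{q_0}$, with a self-adjoint boundary condition at any limit circle endpoint, and let $\sigma_\pm$ be their spectral measures. As in \cite{KKZ}, the $m$-function is
\[
m(\zeta)=-m_+(z)\quad(\Re\zeta>0),\qquad m(\zeta)=m_-(z)\quad(\Re\zeta<0).
\]
It always satisfies their condition (M.1): $m(\bar\zeta)=\overline{m(\zeta)}$ and $\Im m/\Im\zeta>0$ on $\Omega$. Their condition (M.2) asks for an expansion of $m$ up to a curve $|\Re\zeta|=O(|\Im\zeta|^{1-M})$. We weaken it by a logarithm and keep their (M.3).

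\medskip
\noindent\ML\ There are real $m_j$ such that, for every $\varepsilon>0$, as $y=\Im\zeta\to+\infty$,
\[
m(\zeta)=\zeta+\sum_{j=1}^{N-2}m_j\zeta^{-j}+O(|\zeta|^{1-N})\quad\text{for }\ \varepsilon y^{1-M}\log y\le|\Re\zeta|\le y .
\]
(M.3) $\int_{-\infty}^0e^{c|\lambda|^{M/2}}\sigma_\pm(d\lambda)<\infty$ for every $c>0$.
\medskip

The criterion in terms of the potential uses Simon's amplitude \cite{Si}, the solution on $\R^2$ of
\begin{equation}\label{amp}
\partial_xA=\partial_\alpha A+\int_0^\alpha A(x,\beta)A(x,\alpha-\beta)\,d\beta,\qquad A(x,0)=q_0(x).
\end{equation}
Along the lines $x+\alpha=\text{const}$ this is a Volterra equation with first iterate $q_0(x+\alpha)$. Thus $A(x,\alpha)$ depends only on the values of $q_0$ between $x$ and $x+\alpha$. Our main result is the following.

\begin{theorem}\label{T1}
For $q_0\in C^\infty(\R)$ the following are equivalent.

\noindent(a) $\mathrm{KdV}_M$ has a solution in $C^\infty(\R^2)$ with initial value $q_0$.

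\noindent(b) $L_{q_0}$ is limit point at $\pm\infty$, \textup{(M.3)} holds, and \ML\ holds for every $N$.

\noindent(c) $q_0(x)=o(|x|^{2\gamma})$ as $|x|\to\infty$, and for all $T,n>0$
\begin{equation}\label{fbi}
\sup_{|x|\le Tk^{M-1},\ |y-k|\le k/2}\Big|\int_{-1}^1A(x,\alpha)e^{-2iy\alpha-k\alpha^2}d\alpha\Big|=O(k^{-n})\qquad(k\to\infty).
\end{equation}
The solution in (a) is unique. On the set $\mathcal Q^{(M)}$ of these $q_0$, translations and the flows of orders $3,5,\dots,M$ form an action of the group $\{e^h:\ h\text{ a real odd polynomial},\ \deg h\le M\}$.
\end{theorem}

Condition \eqref{fbi} is a nonlinear way of saying that waves of frequency $k$ are negligible wherever they could reach the origin in bounded time.

For finite time intervals we use two conditions depending on $t\neq0$. In the first, $\mu^{(n)}$ is computed from $q_0$ at $x=0$.

\medskip
\noindent(S.1)$_t$ For every $n$, as $\zeta\to\infty$ with $0<|\Re\zeta|\le\Im\zeta$,
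\[
\Big|\frac{m(\zeta)-\mu^{(n)}(\zeta)}{m(\zeta)+\zeta}\Big|\le Ce^{-2t\Re\zeta^M}+O(|\zeta|^{-n}).
\]
(S.2)$_t$ $\int_{-\infty}^0e^{2|t||\lambda|^{M/2}}\sigma_{\operatorname{sgn}t}(d\lambda)<\infty$.

\begin{theorem}\label{T2}
Let $q_0\in C^\infty(\R)$ and let $I\ni0$ be an open interval.

\noindent(i) $\mathrm{KdV}_M$ has a solution in $C^\infty(\R\times I)$ with initial value $q_0$ if and only if $L_{q_0}$ is limit point at $\pm\infty$ and \textup{(S.1)}$_t$, \textup{(S.2)}$_t$ hold for all $t\in I\setminus\{0\}$. The solution is unique.

\noindent(ii) If there is such a solution for $I=(-T,T)$, then for every $j\ge0$
\[
\limsup_{|x|\to\infty}\,|x|^{-(j+2)\gamma}\,|q_0^{(j)}(x)|\le C_{j,M}\,T^{-(j+2)\gamma},
\]
where $C_{j,M}$ depends only on $j$ and $M$.
\end{theorem}

For $M=3$ and $j=0$, the solutions $2x/(3t+3T)$ show that (ii) is sharp up to the constant. For data of finite smoothness we obtain only sufficient conditions.

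\begin{theorem}\label{T3}
Let $q_0$ be continuous and $N\ge M+3$.

\noindent(i) If \ML\ and \textup{(M.3)} hold, then $\mathrm{KdV}_M$ has a solution on $\R^2$ with initial value $q_0$ which is $C^1$ in $t$ and $C^{N-3}$ in $x$.

\noindent(ii) Put $d=M+N-2$. These two conditions hold, and $L_{q_0}$ is limit point at $\pm\infty$, if for some $r\ge d$
\[
q_0\in C^r(\R),\qquad q_0(x)=o(|x|^{2\gamma}),\qquad q_0^{(r)}(x)=O(|x|^{(r-d)\gamma}).
\]
\end{theorem}

Hypotheses (A), (B) of \cite[Theorem 1.3]{KKZ} imply those of (ii). Their upper bound on $q_0$ is no longer needed, and the growth is raised to the limit allowed by Theorem \ref{T1}. We do not claim that the number of derivatives is optimal; for bounded data \cite{Zh} needs two fewer.

\begin{example}\label{ex}
Write $\langle x\rangle=(1+x^2)^{1/2}$.

\noindent1. Suppose $q_0^{(j)}=O(|x|^{a+\beta j})$ for all $j$, with some $a$ and $0\le\beta<\gamma$. By Theorems \ref{T1} and \ref{T3}(ii), $q_0\in\mathcal Q^{(M)}$ if and only if $q_0=o(|x|^{2\gamma})$. For instance $\langle x\rangle^{2\gamma}\sin(\langle x\rangle^{1+\beta})/\log(2+x^2)\in\mathcal Q^{(M)}$.

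\noindent2. The potential $\langle x\rangle^{2\gamma}/\log\log(16+x^2)$ belongs to $\mathcal Q^{(M)}$ but violates \textup{(M.2)} of \cite{KKZ} (see Section 7.3). So the logarithm in (b) cannot be omitted.
\end{example}

Section 2 contains a comparison lemma for Riccati equations. Section 3 shows that the WT-functions of an arbitrary smooth solution follow the Lax pair. Section 4 constructs the flow, and Section 5 deduces the spectral criteria. Section 6 proves the growth bound, and Section 7 treats the conditions on the potential.

\section{Riccati equations and WT-functions}

A prime denotes $\partial_x$, and $\check u(\zeta)=u(-\zeta)$. We call $u$ real if $u(\bar\zeta)=\overline{u(\zeta)}$. A ray is a half-line in $\Omega$ issuing from $0$.

We recall the standard algebra of the hierarchy \cite[Chapter 1]{GH}. If $q^{(i)}$ has weight $i+2$, then $R_j$ is homogeneous of weight $2j$, with linear part $-2^{1-2j}q^{(2j-2)}$. Put $B=\sum_{2j<M}R_j\zeta^{M-1-2j}$. Then $\mathrm{KdV}_M$ is the compatibility condition of
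\begin{equation}\label{lax}
f''=(q+\zeta^2)f,\qquad\partial_tf=Bf'-\tfrac12B'f .
\end{equation}
Equivalently, $\partial_tL_q=[P,L_q]$ for a skew-symmetric differential operator $P$ that acts on solutions of the first equation as $B\partial_x-\frac12B'$. We have
\[
\partial_t\binom f{f'}=\A\binom f{f'},\qquad
\A=\begin{pmatrix}-B'/2&B\\B(q+\zeta^2)-B''/2&B'/2\end{pmatrix}.
\]
The quotient $m=-f'/f$ satisfies \eqref{ric} and
\begin{equation}\label{rict}
\partial_tm=Bm^2+B'm+\tfrac12B''-B(q+\zeta^2).
\end{equation}
When $q$ solves $\mathrm{KdV}_M$, the series $\mu$ solves \eqref{rict} formally. For every $q$,
\begin{equation}\label{phase}
B\mu+\tfrac12B'=\zeta^M+O(\zeta^{-1}).
\end{equation}

By the Schwarz-Pick lemma, a Herglotz function $G$ satisfies
\begin{equation}\label{pick}
\Big|\frac{G(z)}{G(i\rho)}\Big|^{\pm1}\le\frac{|z|^2+\rho^2}{\rho\,|\Im z|}\qquad(\rho>0).
\end{equation}
Put $Y=(1,-m)^{\mathsf T}$. The Weyl matrix
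\[
\V(z)=\frac{Y\check Y^{\mathsf T}+\check YY^{\mathsf T}}{2(m-\check m)}\qquad(\Re\zeta>0)
\]
is a matrix Herglotz function, and its measure $\Sigma$ is the spectral matrix of $L_q$. With $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$,
\begin{equation}\label{rank}
\V+\tfrac12J=Y\check Y^{\mathsf T}/(m-\check m),
\end{equation}
so $\V$ determines $m$. We write $m(x,\zeta)$ for the $m$-function of $q(x+\cdot)$. It solves \eqref{ric}.

\begin{lemma}\label{comp}
Let $\Im\zeta\ge\delta|\zeta|>0$, and let $m(s)$, $0\le s\le\ell$, solve $\dot m=bm^2+b_1m+b_0$ with $\Im m>0$. Let $\nu_1,\nu_2$ satisfy
\[
\dot\nu_j=b\nu_j^2+b_1\nu_j+b_0+e_j,\qquad|e_j|\le\varepsilon_j|\zeta|,\qquad|\nu_1-\zeta|+|\nu_2+\zeta|\le\delta|\zeta|/2 .
\]
There is a constant $C_\delta$ such that $\Re\big(b(\nu_1-\nu_2)\big)\ge\theta+C_\delta\varepsilon_2$ on $[0,\ell]$ implies
\[
\Big|\frac{m(0)-\nu_1(0)}{m(0)+\zeta}\Big|\le C_\delta\Big(e^{-\theta\ell}+\varepsilon_1\int_0^\ell e^{-\theta s}ds\Big).
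\]
\end{lemma}

\begin{proof}
Since $|m+\zeta|\ge\delta|\zeta|$, the quantities $|m-\nu_2|$ and $|m+\zeta|$ are comparable, and $r=(m-\nu_1)/(m-\nu_2)$ is bounded in terms of $\delta$. A computation gives
\[
\dot r=\Big(b(\nu_1-\nu_2)+\frac{(1-r)e_2}{\nu_1-\nu_2}\Big)r-\frac{(1-r)e_1}{\nu_1-\nu_2}.
\]
Regard this as a linear equation and integrate from $\ell$ down to $0$.
\end{proof}

Apply the lemma to \eqref{ric}, reversing the $x$-axis if $\Re\zeta<0$. For continuous $q$, the choice $\nu_1=-\nu_2=\zeta$ gives $m(x,\zeta)=\zeta+O(\zeta^{-1})$ on rays. For smooth $q$, take $\nu_1=\mu^{(n')}$ and $\nu_2=\check\nu_1$, with $n'$ and $\ell$ large. This gives
\begin{equation}\label{asy}
m(x,\zeta)=\mu^{(n)}(x,\zeta)+O(|\zeta|^{-n})\qquad(|\Im\zeta|\ge\delta|\zeta|,\ |\Re\zeta|\ge\log|\zeta|).
\end{equation}
These estimates are uniform in the boundary conditions, and locally uniform in $x$ and in a smooth parameter $t$.

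The next lemma is the usual argument for the Borg-Marchenko theorem (cf.\ \cite{Be}).

\begin{lemma}\label{uniq}
Let $h$ be an odd polynomial. Let the matrix $U(z)$, with $\det U=1$, and the row $v(z)$ be entire of finite order. Suppose that on every ray
\[
UY=e^{-h}\big(1+o(1),\,-\zeta+o(\zeta)\big)^{\mathsf T},\qquad vY=e^{-h}(1+o(1)).
\]
Then $v$ is the first row of $U$.
\end{lemma}

\begin{proof}
The entire row $vU^{-1}=(vY,v\check Y)(UY,U\check Y)^{-1}$ tends to $(1,0)$ on every ray. By the Phragm\'en-Lindel\"of theorem it is constant.
\end{proof}

\section{Evolution of the WT-functions}

In this section $q\in C^\infty(\R\times I)$ is any solution of $\mathrm{KdV}_M$, and $I\ni0$ is open. Under boundedness assumptions the evolution of $\V$ is known \cite{Ry,LY}. Here no assumption at infinity is available.

\begin{proposition}\label{evol}
For each $t\in I$, $L_{q(t)}$ is limit point at $\pm\infty$. Its $m$-function $m(x,t,\zeta)$ satisfies \eqref{rict}.
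\end{proposition}

\begin{proof}
For each $t$ choose boundary conditions at the limit circle endpoints, if any, and let $\V_t,\Sigma_t$ be the resulting Weyl and spectral matrices. By \eqref{asy} and \eqref{pick}, $\int(1+\lambda^2)^{-1}\tr d\Sigma_t$ is locally bounded in $t$, uniformly in these choices.

\emph{Step 1.} We use the wave equation method of Levitan and Marchenko \cite{LS}. Let $\mathcal P$ consist of the functions $F(\lambda)=\int\varphi(s)\cos(s\sqrt\lambda)\,ds$ with even $\varphi\in C_c^\infty(\R)$. This class is stable under multiplication by polynomials and by $\cos(s\sqrt\lambda)$. Define $F(L)u=\int\varphi(s)v(s)\,ds$, where $v_{ss}+L_{q(t)}v=0$, $v(0)=u$, $v_s(0)=0$. By Riemann's formula, $F(L)$ has a kernel $\mathcal N_F(x,y,t)$ that is smooth and vanishes for large $|x-y|$. Since $\partial_t-P$ commutes with $L_q$ and $P$ is skew-symmetric,
\[
\partial_t\mathcal N_F=(P_x+P_y)\mathcal N_F .
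\]

Let $\Psi(x,\lambda)$ be the column of the two solutions of $L_{q(t)}f=\lambda f$ with data $(1,0)$ and $(0,1)$ at $x=0$. Then $\int\mathcal N_F(x,y)\Psi(y,\lambda)\,dy=F(\lambda)\Psi(x,\lambda)$. Parseval's identity for $\mathcal N_F(0,\cdot)$ and $\partial_x\mathcal N_F(0,\cdot)$ shows that $\mathcal P\subset L^2(\tr\Sigma_t)$. Hence $\int_{-\infty}^0e^{s\sqrt{|\lambda|}}\tr d\Sigma_t<\infty$ for all $s$, and the inversion formula $\mathcal N_F(x,y)=\int F\,\Psi(x)^{\mathsf T}d\Sigma_t\,\Psi(y)$ may be differentiated in $x$ and $y$. Thus
\[
\int F\,d\Sigma_t=\big(\partial_x^i\partial_y^j\mathcal N_F(0,0,t)\big)_{i,j=0,1}.
\]
This matrix is smooth in $t$ and independent of the boundary conditions, and
\begin{equation}\label{weak}
\frac d{dt}\int F\,d\Sigma_t=\int F\,\big(\A\,d\Sigma_t+d\Sigma_t\,\A^{\mathsf T}\big),
\end{equation}
where $\A$ is taken at $x=0$, $z=\lambda$.

\emph{Step 2.} Fix compact intervals $I_1\subset\operatorname{int}I_2$ with $I_2\subset I$, and $\chi\in C_c^\infty(\operatorname{int}I_2)$ with $0\le\chi\le1$ and $\chi=1$ on $I_1$. Fix $F\in\mathcal P$ with $\varphi\ge0$ and $\int\varphi=1$, so that $F\ge1$ on $(-\infty,0]$. Set
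\[
e(s,t)=\int F\cos(s\sqrt\lambda)\tr d\Sigma_t,\qquad
v(t)=\int F\cos(s\chi(t)\sqrt\lambda)\,d\Sigma_{t,12}.
\]
Let $s\ge1$. Since $\tr\A=0$, \eqref{weak} gives
\[
\dot v=\int F\Big\{\cos(s\chi\sqrt\lambda)\big(\A_{21}d\Sigma_{11}+\A_{12}d\Sigma_{22}\big)-s\dot\chi\sqrt\lambda\sin(s\chi\sqrt\lambda)\,d\Sigma_{12}\Big\}.
\]
For $\lambda=-\kappa^2$ with $\kappa$ large,
\[
\A_{21}\ge\tfrac12\kappa^{M+1},\qquad\A_{12}\ge\tfrac12\kappa^{M-1},\qquad2\kappa|d\Sigma_{12}|\le\kappa^2d\Sigma_{11}+d\Sigma_{22}.
\]
So the expression in braces is at least $\cosh(s\chi\kappa)\tr d\Sigma$ when $\kappa\ge Cs^\gamma$. The remaining $\lambda$ contribute $O(e^{Cs^{1+\gamma}})$, and therefore
\[
\dot v(t)\ge e(s\chi(t),t)-Ce^{Cs^{1+\gamma}}.
\]
We have $e\ge-C$, and the values of $v$ at the ends of $I_2$ do not depend on $s$. Integration gives $\int_{I_1}e(s,t)\,dt\le Ce^{Cs^{1+\gamma}}$. By \eqref{weak}, $|\partial_te(s,t)|\le C(e(s+1,t)+C)$, so a bound of the same form holds for $\sup_{I_1}e(s,\cdot)$. Since $1+\gamma<2$, we may integrate it against a Gaussian in $s$ and obtain
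\begin{equation}\label{mom}
\sup_{t\in I_1}\int_{-\infty}^0e^{\tau|\lambda|}\tr d\Sigma_t<\infty\qquad\text{for every }\tau>0 .
\end{equation}

\emph{Step 3.} Let $\nu$ be a signed measure that annihilates $\mathcal P$, and whose variation grows polynomially on $[0,\infty)$ and has the moments \eqref{mom}. Averaging $\int F\cos(s\sqrt\lambda)\,d\nu=0$ against Gaussians gives $\int Fe^{-\tau\lambda}d\nu=0$ for all $\tau>0$ and $F\in\mathcal P$. Hence $\nu=0$.

It follows that $\Sigma_t$ does not depend on the boundary conditions. Two choices of $\V_t$ then differ by a polynomial, which vanishes by \eqref{asy}. By \eqref{rank} both endpoints are limit point. In particular $\V_t$ is continuous in $t$.

For $\psi\in C_c^\infty(I)$ the measure $\int\{\dot\psi\Sigma_t+\psi(\A\Sigma_t+\Sigma_t\A^{\mathsf T})\}\,dt$ annihilates $\mathcal P$ by \eqref{weak}, so it is zero. The Herglotz representation then shows that
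\[
\int\big\{\dot\psi\V_t+\psi(\A\V_t+\V_t\A^{\mathsf T})\big\}\,dt
\]
is a polynomial in $z$. It tends to zero on rays, by \eqref{asy} and because $\mu$ solves \eqref{rict} formally. Thus $\partial_t\V=\A\V+\V\A^{\mathsf T}$. In other words $\V_t=U\V_0U^{\mathsf T}$, where $\partial_tU=\A U$ and $U(0)$ is the identity. As $UJU^{\mathsf T}=J$, \eqref{rank} shows that $Y_t$ is proportional to $UY_0$ on $\Omega$. This is \eqref{rict} at $x=0$. Any other $x$ follows by translation.
\end{proof}

\begin{lemma}\label{nec}
For every $t\in I\setminus\{0\}$, $q(\cdot,0)$ satisfies \textup{(S.2)}$_t$, and \textup{(S.1)}$_t$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
By the symmetry $(x,t)\mapsto(-x,-t)$ we may take $t>0$. Condition (S.1)$_t$ is trivial where $\Re\zeta^M\le0$. Elsewhere apply Lemma \ref{comp} to \eqref{rict} on $[0,t]$, with $\nu_1=\mu^{(n')}$, $\nu_2=\check\nu_1$ and $n'$ large. By \eqref{phase} we may take $\theta=2\Re\zeta^M-O(|\zeta|^{-1})$, which gives (S.1)$_t$.

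In the basis $(1,-\nu_1)^{\mathsf T},(1,-\nu_2)^{\mathsf T}$, the system $\partial_tU=\A U$ has coefficient matrix $\operatorname{diag}(-\zeta^M,\zeta^M)+O(\zeta^{-1})$. For $|\arg\zeta|\le\pi/(4M)$, Gronwall's inequality gives
\[
U_{12}(t)=(2\zeta)^{-1}e^{t\zeta^M}(1+o(1)),\qquad U_{22}(t)/U_{12}(t)=\zeta(1+o(1)).
\]
By Cauchy's estimate, the $z$-derivative of the real function $-U_{22}/U_{12}$ is $(1+o(1))/(2\kappa)$ on the disc $|z+\kappa^2|\le1$, as $\kappa\to\infty$. So its imaginary part is at least $\Im z/(4\kappa)$ on the upper half of the disc. Proposition \ref{evol} gives
\[
m_+|_{t=0}+\frac{U_{11}}{U_{12}}=\frac{-U_{12}^{-2}}{m_+|_{t}-U_{22}/U_{12}} .
\]
Since $m_+|_t$ is Herglotz, the right side is bounded on the disc by $e^{-2t\kappa^M(1+o(1))}/|\Im z|$. Multiply by $1-(z+\kappa^2)^2$ and integrate over the boundary circle. This yields
\[
\int\big(1-(\lambda+\kappa^2)^2\big)_+\,\sigma_+(d\lambda)\le e^{-2t\kappa^M(1+o(1))}.
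\]
Hence (S.2)$_{t'}$ holds for $0<t'<t$, which suffices because $I$ is open.
\end{proof}

\section{Construction of the flow}

We keep the scheme of \cite{Ko,KKZ}: a Fredholm equation is built from $m$, and the Herglotz property makes it solvable. In place of Toeplitz operators and tau-functions we use the $\db$-dressing of Zakharov and Manakov \cite{ZM}, with a non-analytic extension of the data as in \cite{MM}.

\subsection{Regularization of the $m$-function}

Let $m$ be the $m$-function of a continuous $q_0$. A \emph{box} $\mathcal H$ is a set of polynomials $h=x\zeta+\sum_jt_j\zeta^j$, where $j$ runs over some odd integers in $[3,M]$ and each coefficient runs over a bounded open interval containing $0$. Put
\[
E(\zeta)=\sup_{h\in\mathcal H}|e^{2h(\zeta)}|\ge1,\qquad\omega=\Lambda y^{1-M}\log y,\qquad y=|\Im\zeta| .
\]
We call $\mathcal H$ \emph{admissible of order $n$} if, for some $\Lambda>0$ and some real Laurent polynomial $p=\zeta+O(\zeta^{-1})$, the following hold as $\zeta\to\infty$.

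\medskip
\noindent(H.1) $m/\zeta\to1$ for $\omega\le|\Re\zeta|\le y$, and $E|m-p|=O(|\zeta|^{-n-1/2})$ for $\omega\le|\Re\zeta|\le2\omega$.

\noindent(H.2) $E\,\sigma_\pm([\Re z-1,\Re z+1])$ decays faster than any power as $\pm\Re\zeta\to\infty$ with $|\Im z|\le1$.
\medskip

Let $Z$ be the set of large $\zeta$ for which either $|\Re\zeta|\le\min(2\omega,y)$, or $\Re z<0$ and $|\Im z|\le1$. It is a thin neighborhood of the two axes. Along the imaginary axis $E$ is polynomially bounded on $Z$.

Let $\mathcal X$ be the class of locally bounded $u\in L^1(\C)$ such that $\sup_\zeta\int_{|\xi|>R}|u(\xi)||\zeta-\xi|^{-1}d^2\xi\to0$ as $R\to\infty$. For such $u$, the function $\mathcal Cu(\zeta)=\pi^{-1}\int u(\xi)(\zeta-\xi)^{-1}d^2\xi$ is continuous, vanishes at infinity and satisfies $\db\mathcal Cu=u$. Moreover $\phi\mapsto\mathcal C(u\phi)$ is compact on $C_b(\C)$. Both statements follow by truncation from the case of compact support.

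\begin{lemma}\label{reg}
Let $\mathcal H$ be admissible of order $n$. There is a real $\fm\in C^\infty(\C)$ with $|\fm-\zeta|\le|\zeta|/2$, equal to $\zeta$ near $0$ and to $m$ for large $\zeta\notin Z$, such that $w=\db\fm/(\fm-\check\fm)$ satisfies
\begin{equation}\label{wb}
(1+|\zeta|)^nEw\in\mathcal X,\qquad\text{and}\qquad E|m-\fm|\le C|\zeta|^C/|\Im z|\ \text{ for large }\zeta .
\end{equation}
\end{lemma}

\begin{proof}
First let $\zeta$ be large. For $|\Re\zeta|\le y$ put $\fm=m+\chi(\Re\zeta/\omega)(p-m)$, where $\chi$ is an even cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then $\fm/\zeta\to1$. The function $|\zeta|^nE|w|$ is supported in $|\Re\zeta|\le2\omega$ and is $O(y^{-3/2}/\omega)$. In the integral defining $\mathcal X$, the part $|\Im(\xi-\zeta)|\ge1$ is $O(R^{-1/2})$ and the rest is $O(R^{-3/2}\log R)$. The second bound in \eqref{wb} follows from \eqref{pick}.

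For $\pm\Re\zeta\ge y$ put $\fm=\mp(m_\pm*\varrho)(z)$, where $\varrho$ is a radial mollifier supported in the unit disc of the $z$-plane. By the mean value property $\fm=m$ for $|\Im z|\ge1$. For $|\Im z|\le1$, both $|\db\fm|/|\zeta|$ and $|\Im z||m-\fm|$ are at most $C\sigma_\pm([\Re z-1,\Re z+1])$. So \eqref{wb} follows from (H.2). To see that $\fm/\zeta\to1$ here, split off from $m_\pm$ the Cauchy transform of the finite measure $\sigma_\pm|_{(-\infty,0)}$. Its mollification is bounded. The remainder is Herglotz, analytic off $[0,\infty)$, and asymptotic to $-\sqrt{-z}$ on nonreal half-lines. By Vitali's theorem the same asymptotics holds throughout $\Re z\le0$.

Finally multiply $\fm-\zeta$ by a radial cutoff that vanishes on a large disc.
\end{proof}

\subsection{Invertibility}

Let $n\ge M+1$. For $h\in\mathcal H$ define a compact operator on $C_b(\C)$ by
\[
\mathcal T_h\phi=\mathcal C\big(w(\phi-e^{2h}\check\phi)\big).
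\]
If $\phi-\mathcal T_h\phi$ is constant, then $\ff=e^{-h}\phi$ solves
\begin{equation}\label{dbar}
\db\ff=w(\ff-\check\ff).
\end{equation}
Write $\ff=a+b\fm$ with $b=(\ff-\check\ff)/(\fm-\check\fm)$. Both $a$ and $b$ are even, and they are analytic near $0$. Equation \eqref{dbar} says that $\db a+\fm\db b=0$, and reflection gives $\db a+\check\fm\db b=0$. So $a$ and $b$ are entire functions of $z$, clearly of finite order. The function $f=a+bm$ on $\Omega$ satisfies
\begin{equation}\label{fphi}
e^hf=\phi+(m-\fm)\frac{\phi-e^{2h}\check\phi}{\fm-\check\fm}.
\end{equation}

\begin{lemma}\label{inv}
$1-\mathcal T_h$ is invertible for every $h\in\mathcal H$.
\end{lemma}

\begin{proof}
By the Fredholm alternative and the reality of $w$ and $h$, it suffices to show that a real $\phi=\mathcal T_h\phi$ is zero. Since $\zeta\db\phi\in\mathcal X$, we have $\phi=O(\zeta^{-1})$. Put
\[
G(z)=\frac{f\check f}{m-\check m}=v\V v^{\mathsf T},\qquad v=(a,-b),\quad\Re\zeta>0 .
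\]
By \eqref{fphi}, \eqref{wb} and \eqref{pick}, $G(is)=O(s^{-3/2})$, and $|G|\le C|z|^C/|\Im z|^3$ for large $z$. Near any real point, $G$ is a real analytic function plus the Cauchy transform of a piece of the positive measure $v\Sigma v^{\mathsf T}$. Hence $u=(-\Im G)_+$, extended by zero to $\Im z\le0$, is continuous and subharmonic on $\C$.

The function $u$ grows at most polynomially, by Domar's doubling argument. Indeed, suppose $u\le C_0/|\Im z|^3$ on a disc of radius one. By the sub-mean inequality, a point where $u=s$ has a point where $u\ge2s$ within distance $C(C_0/s)^{1/3}$. If $u/C_0$ were large at the center, iteration would make $u$ unbounded on the disc.

Since $u$ is bounded on the two axes, it is bounded by the Phragm\'en-Lindel\"of theorem, and therefore zero. Thus $\Im G\ge0$ on $\C_+$, and \eqref{pick} together with $G(is)=O(s^{-3/2})$ forces $G=0$. So $f$ vanishes on a quadrant, and $\phi$ vanishes far out on some ray.

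Now $\zeta^2\phi-\mathcal C(\zeta^2\db\phi)$ is a polynomial that tends to zero on this ray, so it is zero. Thus $\zeta^2\phi$ is again in the kernel of $1-\mathcal T_h$, and it vanishes far out on the same ray. By induction all $\zeta^{2j}\phi$ lie in this finite dimensional kernel. Hence $\phi=0$.
\end{proof}

\subsection{Derivation of the KdV equations}

Set
\[
\phi=(1-\mathcal T_h)^{-1}1,\qquad\kappa_1=\frac1\pi\int w(\phi-e^{2h}\check\phi)\,d^2\zeta,\qquad q(h)=-2\partial_x\kappa_1 .
\]
We give $\partial_x$ weight $1$ and $\partial_{t_j}$ weight $j$.

\begin{proposition}\label{exist}
The function $q$ is real and has continuous derivatives up to weight $n-1$ on $\mathcal H$. It solves $\mathrm{KdV}_j$ in each $t_j$, and $q(x\zeta)=q_0(x)$. The value $q(h)$ does not depend on $\mathcal H$, $n$ or $\fm$.
\end{proposition}

\begin{proof}
Reality is clear. By \eqref{wb}, $\mathcal T_h$ is continuously differentiable in operator norm up to weight $n$, and so are $\phi$ and $\kappa_1$. If $w$ is truncated to $|\zeta|\le R$, the corresponding objects converge as $R\to\infty$, with these derivatives and locally uniformly in $h$. So in deriving the equations we may assume that $w$ has compact support. Then $\phi=1+\kappa_1\zeta^{-1}+\cdots$ near infinity.

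Equation \eqref{dbar} is preserved by $\partial_x$, by $\partial_{t_j}$ and by multiplication by $\zeta^2$. By invertibility, a solution $g$ with $e^hg\to0$ is zero. Since
\[
e^h\big(\ff''-(q+\zeta^2)\ff\big)=\phi''-2\zeta\phi'-q\phi=O(\zeta^{-1}),
\]
we get $\ff''=(q+\zeta^2)\ff$. The Laurent series of $-\ff'/\ff$ is therefore $\mu$. With $B$ taken for the order $j$, \eqref{phase} gives
\[
e^h\big(\partial_{t_j}\ff-B\ff'+\tfrac12B'\ff\big)=\partial_{t_j}\phi+\big(B\mu+\tfrac12B'-\zeta^j\big)\phi=O(\zeta^{-1}).
\]
So both equations \eqref{lax} hold, and $q$ solves $\mathrm{KdV}_j$.

Return to the original $w$. The functions $a,b,f$ solve the same Schr\"odinger equation as $\ff$, and on rays $f=e^{-h}(1+o(1))$ and $f'=e^{-h}(-\zeta+o(\zeta))$. For $h=x\zeta$, the transfer matrix of $q_0$ satisfies the hypothesis of Lemma \ref{uniq}, because $m(x,\zeta)=\zeta+O(\zeta^{-1})$. Hence $f$ is the Weyl solution of $q_0$, and $q(x\zeta)=q_0(x)$.

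For general $h$, the determinant of $\left(\begin{smallmatrix}a&-b\\a'&-b'\end{smallmatrix}\right)$ tends to $1$ on rays, so it equals $1$. Lemma \ref{uniq} now shows that any two constructions give the same $f$, and hence the same $q$.
\end{proof}

\section{Proofs of the spectral criteria}

\begin{proof}[Proof of Theorem \ref{T3}(i)]
Given a box, choose $\Lambda$ so small that $E=O(|\zeta|^{1/2})$ for $|\Re\zeta|\le2\omega$. Then \ML\ gives (H.1) with $n=N-2$, and (M.3) gives (H.2). So every box is admissible of order $N-2$. Apply Proposition \ref{exist} to an exhausting sequence of boxes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Necessity is Proposition \ref{evol} and Lemma \ref{nec}.

For sufficiency, take a box $\{x\zeta+t\zeta^M\}$ with $t\in(t_-,t_+)$, where $[t_--\delta,t_++\delta]\subset I$. Use (S.1) and (S.2) at the times $t_\pm\pm\delta$. The second gives (H.2). The first gives $m/\zeta\to1$ for $\omega\le|\Re\zeta|\le\log|\zeta|$, and \eqref{asy} gives it in the rest of the region in (H.1). For $\omega\le|\Re\zeta|\le2\omega$ we get
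\[
E|m-\mu^{(n')}|\le C|\zeta|\big(e^{-2\delta|\Re\zeta^M|}+E|\zeta|^{-n'}\big).
\]
Choosing first $\Lambda$ and then $n'$ large, we see that the box is admissible of every order. Proposition \ref{exist} gives a smooth solution on $\R\times I$.

For uniqueness, take any solution and let $f$ solve \eqref{lax} with $(f,f')=(1,-m)$ at the origin. By Proposition \ref{evol}, $-f'/f=m(x,t,\zeta)$, so that
\[
d\log f=-m\,dx-(Bm+\tfrac12B')\,dt .
\]
By \eqref{asy} and \eqref{phase}, the fundamental matrix of \eqref{lax} satisfies the hypothesis of Lemma \ref{uniq} with $h=x\zeta+t\zeta^M$. So two solutions with the same $q_0$ have the same $f$, and they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}, Part I]
Assume (a). The conditions (S.2)$_t$, $t\ne0$, give (M.3). For $\varepsilon y^{1-M}\log y\le|\Re\zeta|\le\log|\zeta|$ we have $e^{-2|t\Re\zeta^M|}\le y^{-\varepsilon|t|}$. So (S.1)$_{\pm t}$ with $t$ large, together with \eqref{asy}, gives \ML. This proves (b).

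Assume (b). Every box is admissible of every order, so $q(h)$ is a smooth function of all real odd $h$ with $\deg h\le M$. This proves (a). Define $(\mathrm K(e^h)q_0)(x)=q(h+x\zeta)$. This potential has the global solution $q(h+x\zeta+t\zeta^M)$, so it lies in $\mathcal Q^{(M)}$. Uniqueness for each $\mathrm{KdV}_j$, applied to one variable $t_j$ at a time, gives $\mathrm K(e^{h_1})\mathrm K(e^{h_2})=\mathrm K(e^{h_1+h_2})$.
\end{proof}

\section{Growth of solutions}

Suppose $q_0$ has a smooth solution for $|t|<2\tau$. We show that the diagonal Green function at a distant point $x$ is almost analytic for $|\zeta|\gg(|x|/\tau)^\gamma$. The Herglotz property then bounds its Laurent coefficients.

Fix a large $n$. By Section 5 we may take $\fm$ as in Lemma \ref{reg}, with $E\ge e^{2\tau|\Re\zeta^M|}$. Let
\[
|x|\le X,\qquad K=D(X/\tau)^\gamma,\qquad X\to\infty .
\]
In this section $D,c,C$ depend only on $M$, while $C'$ and the rate in $o(1)$ may depend on $q_0,\tau,n$. All estimates are uniform in $|x|\le X$.

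Write the Weyl solution of $q_0$ at $x$ as $f=a+bm$, where $a$ and $-b$ are the solutions with data $(1,0)$ and $(0,1)$ at the origin. Put
\[
G(z)=\frac{f\check f}{m-\check m}=\frac1{m(x,\zeta)-m(x,-\zeta)}\quad(\Re\zeta>0),\qquad S=K|G(iK^2)|,\qquad\Phi=(a,\zeta b).
\]
The function $G$ is Herglotz.

\begin{lemma}\label{sol}
If $D$ is large, then $|\Phi|^2\le CS|\zeta|^{2M}e^{2\tau|\Re\zeta^M|}$ on $Z\cap\{|\zeta|\ge3K\}$.
\end{lemma}

\begin{proof}
We use a weighted maximum principle, in the spirit of Rakhmanov's bounds for polynomials with a given discrete norm \cite{Ra}. Let $\rho_s=\sqrt{\zeta^2+s^2}$ with $\Re\rho_s\ge0$, and put
\[
W(\zeta)=\frac1K\int_K^{2K}\big(X\Re\rho_s+M\log|K+\rho_s|\big)\,ds .
\]
This function is continuous, and harmonic off $\Pi=\{\zeta\in i\R:|\zeta|\ge K\}$. It is Lipschitz with constant $CX$, because $K^{-1}\int_K^{2K}|\zeta|\,|s^2-|\zeta|^2|^{-1/2}ds\le C$. Moreover
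\[
W\ge X|\Re\zeta|+M\log(|\zeta|/2)\ \text{ on }\C,\qquad
W\le CX|\Re\zeta|+M\log(2|\zeta|)\ \text{ for }|\zeta|\ge3K .
\]
For fixed $x$ we have $\Phi=O(e^{X|\Re\zeta|})$, so $|\Phi|e^{-W}\to0$ at infinity. Since $\log|\Phi|-W$ is subharmonic off $\Pi$, its maximum is attained at some $\zeta_0\in\Pi$. By symmetry we may take $\Im\zeta_0\ge K$.

It follows that $|\Phi|\le C|\Phi(\zeta_0)|$ for $|\zeta-\zeta_0|\le1/X$. Put $\zeta_1=\zeta_0+\delta/X$. Cauchy's estimate gives $|\Phi(\zeta_1)-\Phi(\zeta_0)|\le C\delta|\Phi(\zeta_0)|$. At $\zeta_0$ the numbers $a,b$ are real, so $|a\pm\zeta_0b|=|\Phi(\zeta_0)|$. Also $\tau|\Re\zeta_1^M|\ge\delta D^{M-1}$. Choose $\delta$ small and then $D$ large. By Lemma \ref{nec} at $t=\pm\tau$, we have $|m(\pm\zeta_1)\mp\zeta_1|\le\delta|\zeta_1|$. Hence $|f(\pm\zeta_1)|\ge|\Phi(\zeta_0)|/2$. By \eqref{pick}, and since $X\le K^M$,
\[
|\Phi(\zeta_0)|^2\le C|\zeta_1G(-\zeta_1^2)|\le CS|\zeta_0|^4XK^{-3}\le CSe^{2W(\zeta_0)} .
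\]
So $|\Phi|^2\le CSe^{2W}$ on $\C$. On $Z\cap\{|\zeta|\ge3K\}$ we have $CX|\Re\zeta|\le\tau|\Re\zeta^M|$ if $D$ is large, and the lemma follows.
\end{proof}

Put $\ff=a+b\fm$ and $\Gamma=2\zeta\ff\check\ff/(\fm-\check\fm)$. The function $\Gamma$ is smooth and even. It equals $2\zeta G$ for large $\zeta\notin Z$ with $\Re\zeta>0$.

\begin{lemma}\label{green}
We have $S\le C$, and $|\Gamma|\ge1/2$ for $|\zeta|\ge CK$. Moreover $|R_j(x)|\le C(5K)^{2j}$ for $2j\le n-2M$.
\end{lemma}

\begin{proof}
Let $u=\db\Gamma$ for $|\zeta|\ge3K$ and $u=0$ elsewhere. Then $|u|\le C|\Phi|^2(|w|+|\check w|)$. By Lemma \ref{sol} and \eqref{wb}, $\sup|\mathcal Cu|=o(1)S$. Also, $\mathcal Cu$ has an expansion at infinity up to order $\zeta^{2M-n}$, with coefficients $o(1)S$. The even function $\Gamma_0=\Gamma-\mathcal Cu$ is analytic for $|\zeta|>3K$, has finite order, and tends to $1$ on rays. So it is analytic at infinity. By \eqref{asy}, its coefficient of $\zeta^{-2j}$ is $R_j(x)+o(1)S$ for $2j\le n-2M$.

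Consider the circle $\zeta=4Ke^{i\vartheta}$. There \eqref{pick} gives $|2\zeta G|\le CS/|\sin2\vartheta|$. On the part lying in $Z$ we compare $\Gamma$ with $2\zeta f\check f/(m-\check m)$. The difference is at most
\[
C'|\Phi|^2\big(|m-\fm|+|\check m-\check\fm|\big)\big(K/|\sin2\vartheta|\big)^{C'} .
\]
By Lemma \ref{sol} and \eqref{wb}, this gives $|\Gamma|\le S(K/|\sin2\vartheta|)^{C'}$ there. This part has angular measure $O(1/K)$. So the mean of $\log^+(|\Gamma_0|/S)$ over the circle is at most $C+o(1)$. By subharmonicity $|\Gamma_0|\le CS$ for $|\zeta|\ge5K$, and the Schwarz lemma gives
\[
|\Gamma-1|\le CSK^2/|\zeta|^2+o(1)S\qquad(|\zeta|\ge5K).
\]
At $z=iRK^2$ with $R\ge25$, the lower bound in \eqref{pick} now yields
\[
cSR^{-1/2}\le|\Gamma|\le1+CS/R+o(1)S .
\]
Taking $R$ to be a large constant, we get $S\le C$. The other assertions follow from the bound for $|\Gamma-1|$ and Cauchy's estimates for $\Gamma_0$.
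\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Take $\tau=T/2$. We show by induction that $|q_0^{(i)}|\le C_{i,M}K^{i+2}$ on $[-X,X]$ for large $X$. The case $i=0$ is the bound on $R_1=-q_0/2$. The nonlinear terms of $R_j$ have weight $2j$ and involve only derivatives of order at most $2j-4$. So Lemma \ref{green} and the bounds for $i\le2j-4$ give the bound for $i=2j-2$. Interpolation on intervals of length $1/K$ gives it for $i=2j-3$.
\end{proof}

\section{Conditions on the potential}

In this section we write $q$ for $q_0$ and assume $q=o(|x|^{2\gamma})$. By Theorem \ref{T2}(ii), this follows from (a) of Theorem \ref{T1}. For each fixed $T$ we then have $|q|\le K^2$ on $|x|\le2Tk^{M-1}$, with $K=o(k)$ as $k\to\infty$.

Since $q\ge-C(1+|x|)$, both endpoints are limit point. As in \cite{KKZ}, we obtain (M.3) from \cite[Theorem 6.6]{GS}. That theorem shows that if $s\ge1$ and $q\ge-K^2$ on $[0,s+1]$, then
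\[
\int_{-\infty}^0e^{s\sqrt{|\lambda|}}\sigma_+(d\lambda)\le C(1+K^4)e^{2(s+1)K},
\]
where $C$ depends only on $\int_0^1|q|$. With $s=Tk^{M-1}$ we get $\sigma_+((-\infty,-k^2])\le e^{-Tk^M(1-o(1))}$ for every $T$. The same holds for $\sigma_-$. So (M.3) holds, and only \ML\ is in question.

\subsection{Asymptotic expansion of the $m$-function}

\begin{lemma}\label{prop}
Fix $c,T>0$ and $d\ge M$. Let $k=\Im\zeta\to\infty$ with $k^{1-M}\le|\Re\zeta|\le k$. Let $\nu(x,\xi)$ be $C^1$ in $|x|\le Tk^{M-1}$ and analytic in $\xi$ on the $ck$-neighborhood of the segment $[-\bar\zeta,\zeta]$. Suppose that there
\[
\nu=\xi+o(k),\qquad\nu'-\nu^2+q+\xi^2=O(k^{-d}).
\]
Then
\[
\Big|\frac{m(\zeta)-\nu(0,\zeta)}{m(\zeta)+\zeta}\Big|\le Ce^{-Tk^{M-1}|\Re\zeta|}+O(k^{M-2-d}).
\]
\end{lemma}

\begin{proof}
By reflection we may assume $\Re\zeta>0$. Put $\nu_1=\nu$ and $\nu_2(x,\xi)=\overline{\nu(x,-\bar\xi)}$. The difference $\nu_1-\nu_2$ is purely imaginary on $i\R$, and its $\xi$-derivative on the segment is $2+o(1)$. So its real part at $\zeta$ is at least $\frac32\Re\zeta$. Apply Lemma \ref{comp} with $\theta=\Re\zeta$ and $\ell=Tk^{M-1}$.
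\end{proof}

In the region of \ML\ the exponential term is at most $Ck^{-\varepsilon T}$, and $T$ is at our disposal.

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Put $\eta=k^{-(d+2)/r}$. On $|x|\le Tk^{M-1}$ we have $|q|\le k^2$ and $|q^{(r)}|\le Ck^2(\eta k)^r$. Interpolation on intervals of length $1/(\eta k)\le k$ gives $|q^{(j)}|\le Ck^2(\eta k)^j$ for $j\le r$. For $|\xi|$ comparable to $k$, define the WKB terms by
\[
\beta_0=\xi\sqrt{1+q/\xi^2},\qquad2\beta_0\beta_{j+1}=\beta_j'-\sum_{i=1}^j\beta_i\beta_{j+1-i}.
\]
For $j\ge1$, $\beta_j$ is a real linear combination of terms $\beta_0^{1-j-2l}q^{(i_1)}\cdots q^{(i_l)}$ with $l\ge1$ and $i_1+\dots+i_l=j$. So $\beta_j=O(k\eta^j)$, and $\nu=\sum_{j<r}\beta_j$ solves \eqref{ric} up to an error $O(k^2\eta^r)=O(k^{-d})$. Lemma \ref{prop}, with $T$ large, gives
\[
m(\zeta)-\nu(0,\zeta)=O(k^{M-1-d})=O(k^{1-N})
\]
in the region of \ML. Finally, $\nu(0,\zeta)$ is a fixed convergent real Laurent series $\zeta+O(\zeta^{-1})$.
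\end{proof}

\subsection{The local criterion}

Now let $q$ be smooth. All estimates below are uniform for $|x|\le Tk^{M-1}$, with $T$ fixed but arbitrary. The iteration for \eqref{amp} is majorized by the one for the constant potential $-K^2$. This gives the Bessel function bound of \cite{GS},
\[
|A(x,\alpha)|\le KI_1(2K|\alpha|)/|\alpha|\le K^2e^{2K|\alpha|}\qquad(|\alpha|\le1).
\]
Define the entire functions
\[
F_\pm(\zeta)=\int_0^{\pm1}A(x,\alpha)e^{-2\alpha\zeta-k\alpha^2}d\alpha .
\]
The integral in \eqref{fbi} is $F_+(iy)-F_-(iy)$.

\begin{lemma}\label{gauss}
Let $|\Re\zeta|\le k/8$ and $k/4\le\Im\zeta\le2k$, and fix $\varepsilon_0>0$.

\noindent(i) We have $|m(x,\zeta)|\le Ck^2/|\Re\zeta|$. If $\pm\Re\zeta\ge\varepsilon_0k$, then
\[
m(x,\zeta)=\zeta+\int_0^{\pm1}A(x,\alpha)e^{-2\alpha\zeta}d\alpha+O(e^{-|\Re\zeta|})=\zeta+o(k).
\]
(ii) If $\pm\Re\zeta\ge0$ and $|\Im\zeta-k|\le k/2$, then
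\[
F_\pm(\zeta)=\frac1{i\sqrt{\pi k}}\int\big(m(x,\xi)-\xi\big)e^{(\xi-\zeta)^2/k}d\xi+O(e^{-k/30}).
\]
The path is the upward segment $\Re\xi=\pm\max(\sqrt k,|\Re\zeta|)$, $|\Im(\xi-\zeta)|\le k/4$. In particular $|F_\pm(\zeta)|\le Ck^2/|\Re\zeta|$.
\end{lemma}

\begin{proof}
We treat the upper sign. Put $\hat A(\zeta)=\int_0^1Ae^{-2\alpha\zeta}d\alpha$. For $\Re\zeta\ge\varepsilon_0k$ we have $\hat A=o(k)$. By \eqref{amp}, $\nu_1=\zeta+\hat A$ solves \eqref{ric} up to the error
\[
A(x,1)e^{-2\zeta}-\iint_{\alpha,\beta\le1<\alpha+\beta}A(x,\alpha)A(x,\beta)e^{-2(\alpha+\beta)\zeta}d\alpha\,d\beta=O\big(k^4e^{2K-2\Re\zeta}\big).
\]
Lemma \ref{comp} with $\nu_2=-\zeta$, $\theta=\Re\zeta$ and $\ell=2$ gives the formula in (i). The bound on $|m|$ then follows from \eqref{pick}.

For (ii), the Gaussian integral gives
\[
F_+(\zeta)=\frac1{i\sqrt{\pi k}}\int_{\Re\xi=k/8}\hat A(\xi)e^{(\xi-\zeta)^2/k}d\xi .
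\]
The part $|\Im(\xi-\zeta)|\ge k/4$ is $O(k^Ce^{k/64-k/16})$. On the rest, replace $\hat A$ by $m-\xi$ using (i), and shift the segment. The horizontal pieces obey the same bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}, Part II]
\emph{(a) implies (c).} It remains to prove \eqref{fbi}. Use Section 6 with $X=Tk^{M-1}$, and with $\tau$ so large that Lemmas \ref{sol} and \ref{green} apply for $|\xi|\ge k/4$. Consider the rectangle $|\Re\xi|\le\sqrt k$, $|\Im\xi-y|\le k/4$. There $|\ff\check\ff|\ge c$, so $|\ff|^{-1}\le C|\Phi|$. The smooth function $g=-\ff'/\ff$ equals $m(x,\xi)$ off $Z$, and
\[
|\db g|=|\ff^{-2}\db\fm|\le C|\xi|^{2M+1}E|w| .
\]
Also, $g$ is bounded on the rectangle by a power of $k$. Off $Z$ this is Lemma \ref{gauss}(i). On $Z$, Lemma \ref{sol} bounds $\ff^{\pm1}$ by a power of $k$ for all $|x|\le X$, and integrating $\ff''=(q+\xi^2)\ff$ from $0$ bounds $\ff'$.

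Apply Stokes' formula to $(g-\xi)e^{(\xi-iy)^2/k}$ on the rectangle. The horizontal sides are exponentially small, and the area integral is $O(k^{2M+1-n})$ by \eqref{wb}. By Lemma \ref{gauss}(ii), the vertical sides give $i\sqrt{\pi k}\,(F_+(iy)-F_-(iy))$ up to an exponentially small error. Since $n$ is arbitrary, \eqref{fbi} follows.

\emph{(c) implies (b).} We construct a function $\nu$ to which Lemma \ref{prop} applies. Let $D_r=\{|\zeta-ik|\le rk\}$ and $D^*=D_{1/10}\cap\{|\Re\zeta|\ge\varepsilon_0k\}$. By the two constants theorem we can fix $\varepsilon_0>0$ so that every analytic $g$ on $D_{1/10}$ satisfies
\begin{equation}\label{two}
\sup_{D_{1/20}}|g|\le\big(\sup_{D^*}|g|\big)^{3/4}\big(\sup_{D_{1/10}}|g|\big)^{1/4}.
\end{equation}

Let $F=F_\pm$ for $\pm\Re\zeta>0$. Subtract from $F$ the Cauchy integral of its jump across $i[k/2,3k/2]$. The result $F_0$ is analytic on $D_{1/8}$. By \eqref{fbi}, $|\Re\zeta|\,|F_0-F|$ decays faster than any power of $k$. So $|F_0|\le Ck^2/|\Re\zeta|$ by Lemma \ref{gauss}(ii). The maximum principle for $((\zeta-ik)^2+k^2/64)F_0$ then gives $F_0=O(k)$ on $D_{1/9}$.

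Next we remove the Gaussian factor. Fix a large $n$ and put
\[
H(x,\zeta)=\zeta+\sum_{j<n}\frac{(k/4)^j}{j!}\,\partial_\zeta^{2j}F_0 .
\]
Then $H=O(k)$ on $D_{1/10}$. Since $|1-e^{-k\alpha^2}\sum_{j<n}(k\alpha^2)^j/j!|\le(k\alpha^2)^n$, Lemma \ref{gauss}(i) gives
\[
H=m(x,\zeta)+O(k^{1-n})\quad\text{on }D^* .
\]

Finally we average in $x$. With $\delta=k^{-n/2}$ put
\[
\nu(x,\zeta)=\frac1\delta\int_x^{x+\delta}\Big(H(s,\zeta)+\int_x^sq\Big)ds,
\]
so that
\[
\nu'=\frac1\delta\Big(H(x+\delta,\zeta)-H(x,\zeta)+\int_x^{x+\delta}q\Big)-q(x).
\]
On $D^*$ we have $m=O(k)$, and $m'=O(k^2)$ by \eqref{ric}. Hence $\nu=m+O(k^{2-n/2})$ there, and by \eqref{ric} the error $e=\nu'-\nu^2+q+\zeta^2$ is $O(k^{3-n/2})$. On $D_{1/10}$ we have $\nu=O(k)$ and $e=O(k^{3+n/2})$. By \eqref{two} and \eqref{asy}, on $D_{1/20}$,
\[
\nu=\zeta+o(k),\qquad e=O(k^{3-n/4}),\qquad\nu(0,\zeta)=\mu^{(n)}(\zeta)+O(k^{2-n/4}).
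\]
Since $n$ and $T$ are arbitrary, Lemma \ref{prop} gives \ML\ for $|\Re\zeta|\le\Im\zeta/40$ and every $N$. The remaining sectors are covered by \eqref{asy}.
\end{proof}

\subsection{The logarithm cannot be omitted}

Let $q$ be the second potential of Example \ref{ex}. It lies in $\mathcal Q^{(M)}$ by the first part of that example. Since $q\ge0$ and $q\to\infty$, the function $r=(m-\zeta)/(m+\zeta)$ is a meromorphic inner function in $\Re\zeta>0$. It equals $1$ on $i(0,\infty)$ exactly at the Dirichlet eigenvalues. By Sturm comparison there are $o(k^M\log k)$ of these below $9k^2$. So the variation $\Delta$ of $\arg r$ on $i[k/2,3k]$ is $o(k^M\log k)$.

For $0<\eta\le k/10$ we have
\[
\int_k^{2k}\log\frac1{|r(\eta+iy)|}\,dy\le C\eta\Delta .
\]
It suffices to check this for an exponential factor, where it is clear, and for one Blaschke factor with zero $a+ib$. If $a\le2\eta$ and $b$ is within $\eta$ of $[k,2k]$, the left side is at most $2\pi\eta$ and $\Delta\ge1$. Otherwise the integrand is at most $C\eta$ times the phase derivative $2a/(a^2+(y-b)^2)$.

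Condition (M.2) of \cite{KKZ} would give $r=O(1/k)$ for some $\eta=O(k^{1-M})$. The left side would then be at least $ck\log k$, while the right side is $o(k\log k)$. So (M.2) fails.

\begin{thebibliography}{99}
\bibitem{Be} C. Bennewitz, A proof of the local Borg-Marchenko theorem, Comm. Math. Phys. 218 (2001).
\bibitem{BS} I. N. Bondareva and M. A. Shubin, Equations of Korteweg-de Vries type in classes of increasing functions, J. Soviet Math. 51 (1990).
\bibitem{CKV} A. Chapouto, R. Killip and M. Vi\c{s}an, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, arXiv:2209.07501.
\bibitem{GH} F. Gesztesy and H. Holden, Soliton Equations and Their Algebro-Geometric Solutions, Vol. I, Cambridge Univ. Press, 2003.
\bibitem{GS} F. Gesztesy and B. Simon, A new approach to inverse spectral theory, II, Ann. of Math. 152 (2000).
\bibitem{KKZ} X. Kong, S. Kotani and S. Zhang, Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra, arXiv:2611.29422.
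\bibitem{Ko} S. Kotani, Construction of KdV flow: a unified approach, Peking Math. J. 6 (2023).
\bibitem{LS} B. M. Levitan and I. S. Sargsjan, Introduction to Spectral Theory, Amer. Math. Soc., 1975.
\bibitem{LY} M. Luki\'c and G. Young, Uniqueness of solutions of the KdV-hierarchy via Dubrovin-type flows, arXiv:1910.10237.
\bibitem{MM} K. T.-R. McLaughlin and P. D. Miller, The $\db$ steepest descent method and the asymptotic behavior of polynomials orthogonal on the unit circle with fixed and exponentially varying nonanalytic weights, Int. Math. Res. Pap. (2006).
\bibitem{Me} A. Menikoff, The existence of unbounded solutions of the Korteweg-de Vries equation, Comm. Pure Appl. Math. 25 (1972).
\bibitem{Po} S. I. Pokhozhaev, On the nonexistence of global solutions of the Cauchy problem for the Korteweg-de Vries equation, Funct. Anal. Appl. 46 (2012).
\bibitem{Ra} E. A. Rakhmanov, Bounds for polynomials with a unit discrete norm, Ann. of Math. 165 (2007).
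\bibitem{Ry} A. Rybkin, On the evolution of a reflection coefficient under the Korteweg-de Vries flow, J. Math. Phys. 49 (2008).
\bibitem{Si} B. Simon, A new approach to inverse spectral theory, I, Ann. of Math. 150 (1999).
\bibitem{Wa} Y. Wang, Global well-posedness of the Korteweg-de Vries equation with smooth non-decaying initial data, arXiv:2612.41665.
\bibitem{ZM} V. E. Zakharov and S. V. Manakov, Construction of higher-dimensional nonlinear integrable systems and of their solutions, Funct. Anal. Appl. 19 (1985).
\bibitem{Zh} S. Zhang, Asymptotics of Titchmarsh-Weyl functions near the real axis and an application to the KdV hierarchy, arXiv:2608.06034.
\end{thebibliography}

\end{document}
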